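# Factorizable Discrete Local Systems and Quantum Loop Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The integrands of $q$-hypergeometric solutions of the *qKZ* equation generate difference modules on spaces of colored configurations in $\mathbb C^\times$. We define factorizable systems of such modules and prove that their category is equivalent to a category $\mathcal O$ of modules over a quantum loop algebra. This holds for every symmetrizable Kac–Moody algebra, every $q$, and every step $p$ with $0<|p|<1$. The parameter of the quantum loop algebra is any number whose order equals the order of $q$ on the elliptic curve $\mathbb C^\times/p^{\mathbb Z}$. Thus a rational level leads to a root of unity, as in the Kazhdan–Lusztig theorem. We also show that, for a generic scaling parameter, Jackson integrals identify the discrete de Rham cohomology of a balanced factorizable system with the corresponding module.

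## 1. Introduction

In this paper we classify the factorizable discrete local systems attached to a symmetrizable Kac–Moody algebra $\mathfrak g$. They are built from the phase functions
$$\Phi(t)=\prod_{a\ne b}(q^{\beta_{ab}}t_a/t_b;p)_\infty^{-1}\ \prod_a\prod_{n\ge0}\Psi_a(p^nt_a),\qquad 0<|p|<1 .$$
Each variable $t_a$ carries a simple root, and $\beta_{ab}$ is the scalar product of two such roots. The first product is over pairs with $\beta_{ab}\neq0$, and the $\Psi_a$ are rational functions. A factorizable system consists of finitely generated difference modules with step $p$, one for each finite set of variables. Their dependence on any group of variables in general position relative to the others is prescribed by $\Phi$. The modules may have any rank and may have torsion.

Up to theta functions and rational factors, $\Phi$ is the integrand of the hypergeometric solutions of the *qKZ* equation of [FR]. For $\mathfrak{sl}_2$ and nonresonant parameters, Tarasov and Varchenko [TV] identified the hypergeometric part of its discrete cohomology with a weight space of a module over the quantum loop algebra. They identified the discrete cycles with a weight space of a module over the elliptic quantum group, and suggested that a Kazhdan–Lusztig type theorem on categories of representations should lie behind these facts.

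Our main result is an equivalence of categories
$$\{\text{factorizable discrete local systems with parameters }p,q\}\ \simeq\ \mathcal O\bigl(U_\varepsilon(L\mathfrak g)\bigr),$$
where $\varepsilon\in\mathbb C^\times$ has the same order as $q$ has in $E=\mathbb C^\times/p^{\mathbb Z}$, see Theorems 4.6 and 4.7. No parameter is assumed generic. If $q$ has infinite order in $E$, one can take $\varepsilon=q$. At a rational level $q$ has finite order in $E$, and $\varepsilon$ is a root of unity although $q$ is not. The equivalence passes through a category of modules whose spectral parameters lie on $E$, and in that form it holds for an arbitrary quiver.

The minimal extension of $\Phi$ corresponds to a simple module, see Theorem 4.8. For a generic scaling parameter the discrete de Rham cohomology of any balanced factorizable system lies in the top degree, and Jackson integrals identify its skew-invariant part with a weight space of the corresponding module, see Theorem 5.3.

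The differential prototype of this result is the theorem of Bezrukavnikov, Finkelberg and Schechtman [BFS]. It grew out of [SV] and describes modules over a quantum group as factorizable perverse sheaves. For $D$-modules see [KhS]. Our definition of factorization is modelled on [BFS], and the passage from a rational level to a root of unity parallels [KL].

In the difference case, functors from quantum loop algebras to elliptic quantum groups were studied in [EM] and [GT]. The functor of [GT] is defined on non-congruent integrable modules. Monodromy for quiver varieties is computed in [AO], and the elliptic shuffle algebra is treated as a sheaf on configuration spaces in [YZ]. Simple modules are described by shuffle algebras in [N2]. Discrete de Rham cohomology of rank one systems with generic parameters goes back to [A], [AK]. To our knowledge, a classification of the difference modules themselves has not been given.

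The proof rests on the following observation. A group of variables can be sent to $0$ or to $\infty$ along an orbit of the shifts. The two limits make the stalks of a factorizable system into a bimodule over a shuffle algebra, and the quotient by the left action is the required module. To reverse this construction we glue one degree at a time, in the spirit of [B]. Hopf structures are extracted from perverse sheaves in a similar way in [KaS]. The shuffle algebras and their residue pairing come from [FO], [E], [KoS], [N1].

The equivalence is one of abelian categories. We do not compare braidings, and we do not identify the Gauss–Manin connection with the *qKZ* connection for general $\mathfrak g$.

Definitions and statements occupy Sections 2–5. The proofs are collected in Section 6, except for two facts about shuffle algebras which are proved in the Appendix.

## 2. Factorizable discrete local systems

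### *Phase functions*

Fix $p$ with $0<|p|<1$ and a finite set $I$ of colors. Fix polynomials $z_{ij}(x)$ and rational functions $\Psi_i(x)$, $i,j\in I$, all equal to $1$ at $x=0$. Fix a finite set $\Sigma\subset\mathbb C^\times$ containing the zeros and poles of the $\Psi_i$.

Let $A$ be a finite colored set. We write $z_{ab},\Psi_a$ for the functions labelled by the colors of $a,b\in A$, and put
$$\Phi^\circ_A=\prod_{a\ne b}\prod_{n\ge0}z_{ab}(p^nt_a/t_b)^{-1},\qquad \Phi_A=\Phi^\circ_A\prod_a\prod_{n\ge0}\Psi_a(p^nt_a).\tag{2.1}$$
A Kac–Moody algebra with symmetrized Cartan matrix $(\beta_{ij})$ corresponds to
$$z_{ij}(x)=1-q^{\beta_{ij}}x\quad\text{if }\beta_{ij}\ne0,\qquad z_{ij}=1\quad\text{otherwise}.\tag{2.2}$$

**Example.** Take one color, $z(x)=1-\eta^{-1}x$ and $\Psi(x)=\prod_m(1-\xi_m^{-1}x/x_m)/(1-\xi_mx/x_m)$. Then $\Phi_A$ differs from the short phase function (5.2) of [TV] by theta functions and a rational factor.

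Let $O_A=\mathbb C[t_a^{\pm1}]_{a\in A}$, and let $T_a$ be the shift $t_a\mapsto pt_a$. The shifts generate a group $\Gamma_A\simeq\mathbb Z^A$. Together with the color-preserving permutations they generate a group $W_A$.

From now on $B\subset A$ and $C=A\setminus B$. Call a binomial $t_c-\lambda t_b$ *resonant* if $\lambda$ is congruent modulo $p^{\mathbb Z}$ to a root of $z_{cb}(x)z_{bc}(1/x)$, or if $b,c$ have the same color and $\lambda\in p^{\mathbb Z}$. Let $R_{B,A}\subset O_A$ be the multiplicative set generated by the units, the resonant binomials with $b\in B$, $c\in C$, and the binomials $t_c-\lambda$ with $c\in C$, $\lambda\in p^{\mathbb Z}\Sigma$. Set $\Phi_{B,A}=\Phi_A/(\Phi_B\Phi_C^\circ)$. Then $T_a\Phi_{B,A}/\Phi_{B,A}$ is a ratio of elements of $R_{B,A}$.

### *The quiver*

Let $J=I\times E$. For vertices $u=(i,x)$ and $v=(j,x')$ of $J$ put
$$d_{uv}=\sum_{n\in\mathbb Z}\operatorname{ord}_{p^nx/x'}z_{ij},\qquad \omega_u=\sum_{n\in\mathbb Z}\operatorname{ord}_{p^nx}\Psi_i .\tag{2.3}$$
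We regard $d_{uv}$ as the number of arrows from $u$ to $v$. The vertices lying over $\Sigma$ are called *marked*.

A *divisor* $D$ is a finite sum of vertices, with repetitions allowed. It has a degree $|D|$ and a weight in $\mathbb Z_{\ge0}^I$. It is *linked* if every connected component of its support contains a marked vertex.

A point $w\in(\mathbb C^\times)^A$ labels each $a\in A$ by a vertex, and so defines a divisor. This divisor is linked if and only if, for each $B\ne A$, some element of $R_{B,A}$ vanishes at $w$. In that case we call $w$ linked. The linked points form finitely many $\Gamma_A$-orbits.

### *Discrete local systems and their stalks*

At a point $w$ we use the coordinates $y_a=\log(t_a/w_a)$, so the completed local ring is $\hat O=\mathbb C[[y_a]]_{a\in A}$. Let $M$ be an $O_A\rtimes W_A$-module. The shifts identify its stalks $\hat O\otimes_{O_A}M$ at all points of a $\Gamma_A$-orbit. We denote this common stalk by $\hat M$, the orbit being understood, and write $m_w\in\hat M$ for the germ of $m\in M$ at $w$.

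Let $D$ be the divisor of $w$. The stabilizer of $w$ in $W_A$ acts on $\hat O$ as the group $\mathbf S_D$ of label-preserving permutations. Let $P_D=\hat O^{\mathbf S_D}$, with maximal ideal $\mathfrak m$. We call $M$ a *discrete local system* if it is finitely generated and
$$\hat M=\hat O\otimes_{P_D}\hat M^{\mathbf S_D}\quad\text{at every point.}\tag{2.4}$$
Condition (2.4) says that $M$ lives on the space of unordered configurations.

### *The standard system*

Put $\zeta_{uv}(y,y')=(y-y')^{d_{uv}-\delta_{uv}}$. For labelled variables we write
$$\zeta_{B,C}=\prod_{b\in B,\,c\in C}\zeta_{bc}(y_b,y_c),\qquad Z_{B,C}=\prod_{b\in B,\,c\in C}(y_b-y_c)^{d_{bc}},\qquad \Pi_A=\prod_{a\ne b}(y_a-y_b)^{d_{ab}}.$$
The shuffle product of $F\in P_D$ and $F'\in P_\gamma$ is
$$F*F'=\sum F(y_B)\,F'(y_C)\,\zeta_{B,C}\ \in P_{D+\gamma},\tag{2.5}$$
where the sum is over all partitions of the variables into sets $B,C$ with divisors $D,\gamma$. Let $S_D\subset P_D$ be the ideal generated by the shuffle products of series in one variable. The *shuffle algebra* is $S=\bigoplus_D S_D$, and $S_+=\bigoplus_{D\ne0}S_D$.

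Let $\mathcal I_C$ be the space of functions $h\Phi^\circ_C$, with $h$ rational, whose germ at every point lies in $\Pi_C^{-1}\hat OS_D$. We call it the *standard system*.

**(2.6) Lemma.** *a) $\mathcal I_C$ is a discrete local system with stalks $\Pi_C^{-1}\hat OS_D$.*

*b) It is spanned by functions $h\Phi_C^\circ$ with $h$ homogeneous.*

*c) Let $C=C'\sqcup C''$. After the resonant binomials between $C'$ and $C''$ are inverted, $\mathcal I_C=\mathcal I_{C'}\mathcal I_{C''}\,\Phi_C^\circ/(\Phi^\circ_{C'}\Phi^\circ_{C''})$.*

The lemma is proved in Section 6. On stalks its last claim gives
$$\hat OS_{D'+D''}=\hat OS_{D'}S_{D''}\quad\text{after inverting }\textstyle\prod(y_{c'}-y_{c''}).\tag{2.7}$$

### *Factorization*

Let $\mathcal I_{B,A}=(O_B\otimes\mathcal I_C)[R_{B,A}^{-1}]\,\Phi_{B,A}$. This space of meromorphic functions is stable under $\Gamma_A$.

A *factorizable system* $M$ consists of discrete local systems $M_A$, one for each finite colored set, and $O_A\rtimes\Gamma_A$-linear isomorphisms
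$$\iota_{B,A}:\ M_A[R_{B,A}^{-1}]\ \to\ M_B\otimes_{O_B}\mathcal I_{B,A},\qquad \iota_{A,A}=\mathrm{id}.\tag{2.8}$$
These data must be functorial for color-preserving bijections. For $B'\subset B\subset A$ they must satisfy
$$(\iota_{B',B}\otimes1)\,\iota_{B,A}=\iota_{B',A}\quad\text{after inverting }R_{B',B}R_{B,A}.\tag{2.9}$$
Here $\mathcal I_{B',B}\otimes\mathcal I_{B,A}$ is identified with the localization of $\mathcal I_{B',A}$ by multiplying functions, cf. Lemma 2.6. A morphism is a family of module maps commuting with bijections and with the maps $\iota$. We denote the resulting category by $\mathcal F$.

## 3. The category $\mathcal O$

### *Modules attached to a quiver*

*Local data* for the quiver are series
$$\zeta_{uv}(y,y')=\text{unit}\cdot(y-y')^{d_{uv}-\delta_{uv}},\qquad \chi_u(y)=\text{unit}\cdot y^{\omega_u}.$$
They define a shuffle algebra $S$ as above.

An object of the category $\mathcal O$ is a family of finite-dimensional $P_D$-modules $V_D$, equal to zero unless $D$ is linked, with a right action $f$ and a left action $e$ of $S$. An element $s\in S_\gamma$ acts by maps $f(s):V_D\to V_{D+\gamma}$ and $e(s):V_{D+\gamma}\to V_D$. There are two axioms. First, the resulting maps
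$$V_D\otimes S_\gamma\to V_{D+\gamma},\qquad V_{D+\gamma}\to\operatorname{Hom}(S_\gamma,V_D)\tag{3.1}$$
are linear over $P_{D+\gamma}\subset P_D\hat\otimes P_\gamma$. Second, for vertices $u,v$ and series $h\in S_u$, $h'\in S_v$, we have on $V_D$
$$[e(h),f(h')]=\delta_{uv}\operatorname{Res}_{y}\ h(y)h'(y)\,\chi_u(y)\prod_{a}\frac{\zeta_{au}(y_a,y)}{\zeta_{ua}(y,y_a)}\ dy .\tag{3.2}$$
The product runs over the variables of $P_D$ and is expanded for $|y_a|\ll|y|$.

**(3.3) Lemma.** *Up to an isomorphism preserving the spaces $V_D$, the category $\mathcal O$ does not depend on the units in the local data.*

Unless stated otherwise, we take all the units equal to $1$.

*Remark.* In case (2.2) one may take for $\zeta_{uv}$ the local expansions of $\theta(q^{\beta_{ij}}x/x')/\theta(x/x')^{\delta_{ij}}$ for $\beta_{ij}\neq0$, and for $\chi_u$ those of a ratio of theta functions. So $\mathcal O$ is a category of modules over elliptic currents, cf. [GT], [YZ].

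### *The quantum loop algebra*

Let $\varepsilon\in\mathbb C^\times$. Let $U^+$ be the algebra generated by the colored monomials $e_{i,k}=x^k$, $k\in\mathbb Z$, under the shuffle product with kernels $(x-\varepsilon^{-\beta_{ij}}x')/(x-x')$. Let $U^-$ be the opposite algebra, with generators $f_{i,k}$. The algebra $U_\varepsilon(L\mathfrak g)$ is generated by $U^\pm$ and commuting Cartan currents $\psi_i^\pm(x)$, with the usual conjugation relations and
$$[e_i(x),f_j(x')]=\delta_{ij}\,\delta(x/x')\bigl(\psi_i^+(x)-\psi_i^-(x)\bigr).\tag{3.4}$$
Here $e_i(x)=\sum e_{i,k}x^{-k}$, and similarly for $f_j$.

If $\varepsilon$ is not a root of unity, this is the quantum loop algebra of [N2] up to rescaling the generators. For finite-dimensional $\mathfrak g$ it is Drinfeld's algebra [NT], [N2]. At a root of unity it is the small version, without divided powers. We impose no condition on the leading terms of $\psi_i^\pm$, so shifted algebras are included.

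Fix nonzero rational functions $\psi_i$ and a finite set $\Sigma'\subset\mathbb C^\times$ containing their zeros and poles in $\mathbb C^\times$. The category $\mathcal O_\varepsilon(\psi,\Sigma')$ consists of graded modules $V=\bigoplus_{\alpha\in\mathbb Z_{\ge0}^I}V_\alpha$, where $f_{i,k}$ raises $\alpha_i$ by one, with the following properties.

- Each $V_\alpha$ is a finite-dimensional module over the ring of symmetric Laurent polynomials in variables $x_a$, of which $\alpha_i$ have color $i$.
- The power sums $\pi_{i,n}$ satisfy $[\pi_{i,n},f_{j,k}]=\delta_{ij}f_{j,k+n}$ and $[\pi_{i,n},e_{j,k}]=-\delta_{ij}e_{j,k+n}$.
- The currents $\psi_i^\pm(x)$ act as the expansions at $\infty$ and $0$ of
$$\psi_i(x)\prod_a\frac{x-\varepsilon^{\beta_{ia}}x_a}{\varepsilon^{\beta_{ia}}x-x_a}.\tag{3.5}$$
- The support of $V_\alpha$ consists of linked divisors for the quiver on $I\times\mathbb C^\times$ with arrows $(i,x)\to(j,\varepsilon^{\beta_{ij}}x)$, $\beta_{ij}\ne0$, marked over $\Sigma'$.

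Morphisms preserve all these structures. Formula (3.5) is the usual formula for the eigenvalues of the Cartan currents on a module of highest weight $\psi$, required here at the level of operators. If the matrices $(\varepsilon^{n\beta_{ij}}-\varepsilon^{-n\beta_{ij}})$, $n\neq0$, are invertible, the currents determine the power sums, and we get a full subcategory of graded modules.

**(3.6) Lemma.** *The category $\mathcal O_\varepsilon(\psi,\Sigma')$ is the category $\mathcal O$ of this quiver, for suitable local data with $\omega_{(i,x)}=\operatorname{ord}_x\psi_i$.*

Lemmas 3.3 and 3.6 are proved in Section 6.

## 4. The module attached to a factorizable system

### *Asymptotic maps*

Let $M\in\mathcal F$. Say that $w$ is *$(B,+)$-separated* by $K$ if $K|w_c|<1$ and $K|w_c|<|w_b|$ for all $b\in B$, $c\in C$. Say that it is *$(B,-)$-separated* by $K$ if $|w_c|>K$ and $|w_c|>K|w_b|$. The words "for separated $w$" mean "for all $w$ separated by a large enough $K$". The bound $K$ may depend on the elements under discussion, but not on $w$.

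We always multiply the germ of a function from $\mathcal I_{B,A}$ by $\Pi_A/\Pi_B$. This is compatible with (2.9). Let $\gamma$ be the divisor of $C$. By (2.1) and (2.3), for separated $w$ the germs of $\mathcal I_C\Phi_{B,A}$ generate
$$L^+=Z_{C,B}\,\hat OS_\gamma\qquad\text{or}\qquad L^-=Z_{B,C}\,y_C^\omega\,\hat OS_\gamma,\qquad y_C^\omega=\prod_{c\in C}y_c^{\omega_c},\tag{4.1}$$
according to the sign.

Each element of $R_{B,A}$ is nonzero at separated points. So for separated $w$ an element of $M_B\otimes\mathcal I_{B,A}$ has a germ in $\hat M_B\otimes L^\pm$, and an element of $M_A[R_{B,A}^{-1}]$ has a germ in $\hat M_A$. Two presentations of an element as a fraction give the same germs for separated $w$.

**(4.2) Lemma.** *For each orbit and each sign there is a unique $\hat O$-linear map $\mu^\pm_{B,A}:\hat M_B\otimes L^\pm\to\hat M_A$ such that*
$$(\iota_{B,A}^{-1}x)_w=\mu^\pm_{B,A}(x_w)$$
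*for every $x\in M_B\otimes\mathcal I_{B,A}$ and separated $w$ in the orbit.*

### *The bimodule of stalks*

Put $N_D=\hat M_A^{\mathbf S_D}$ for an orbit with divisor $D$. Define $\partial_{B,C}:P_{D-\gamma}\hat\otimes P_\gamma\to P_D$ as follows: divide by the product of $y_b-y_c$ over pairs with equal labels, and sum over shuffles. By (2.4) it extends to a map from the $\mathbf S_{D-\gamma}\times\mathbf S_\gamma$-invariants of $\hat M_A$ to $N_D$. For $m\in N_{D-\gamma}$ and $s\in S_\gamma$ set
$$s*m=\partial_{C,B}\,\mu^+(m\otimes Z_{C,B}\,s),\qquad m*s=\partial_{B,C}\,\mu^-(m\otimes Z_{B,C}\,y_C^\omega s).\tag{4.3}$$

**(4.4) Lemma.** *Formulae (4.3) make $N=\bigoplus N_D$ an $S$-bimodule.*

Let $N_D^+$ be the $P_D$-submodule generated by the products $s*m$, $s\in S_+$. Define
$$V(M)_D=N_D/N_D^+ ,$$
and write $\bar m$ for the class of $m$. Put $f(s)\bar m=\overline{m*s}$. Let $C$ consist of one variable $y$ with label $u$. Then $\iota_{B,A}(m)/\zeta_{C,B}$ defines a Laurent series $c_u(m)\in V(M)_{D-u}((y))$, and we put $e(h)\bar m=\operatorname{Res}h(y)\,c_u(m)\,dy$.

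**(4.5) Proposition.** *These operators make $V(M)$ an object of $\mathcal O$.*

**Example.** Let $M_\varnothing=\mathbb C$ and $|A|=1$. The stalk $\hat M_A$ receives the lattice $\mathbb C[[y]]$ from the end of the orbit near $0$, and the lattice $y^{\omega_u}\mathbb C[[y]]$ from the end near $\infty$. The space $V(M)_u$ is the quotient by the first lattice. The operator $f$ comes from the second lattice, and $e$ takes the polar part.

### *The equivalence*

**(4.6) Theorem.** *For arbitrary $z_{ij}$, $\Psi_i$ and $0<|p|<1$, the functor $M\mapsto V(M)$ is an equivalence $\mathcal F\to\mathcal O$.*

Now consider case (2.2). Let $\varepsilon\in\mathbb C^\times$ have the same order, finite or infinite, as $q$ has in $E$. Choose an injective map $\jmath$ from the image of $q^{\mathbb Z}\Sigma$ in $E$ to $\mathbb C^\times$ such that $\jmath(qx)=\varepsilon\jmath(x)$. Let $\psi_i$ be a rational function whose divisor on $\mathbb C^\times$ is the image under $\jmath$ of the divisor of $\Psi_i$.

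**(4.7) Theorem.** *The category $\mathcal F$ is equivalent to the category $\mathcal O_\varepsilon(\psi,\jmath\Sigma)$ of $U_\varepsilon(L\mathfrak g)$-modules.*

The map $\jmath$ identifies the parts of the two quivers connected to marked vertices, and it preserves the numbers $\omega_u$. So the statement follows from Theorem 4.6 and Lemmas 3.3, 3.6.

**(4.8) Theorem.** *The category $\mathcal O$ contains an object $L$ which is generated by $L_0=\mathbb C$ and has no nonzero vectors of positive degree killed by all $e(h)$, $h\in S_u$. Let $M^{\min}$ be the corresponding system. Then $M^{\min}_A$ is the smallest nonzero $O_A\rtimes W_A$-submodule of $\mathbb C(t)\Phi_A$ satisfying (2.4).*

We call $M^{\min}$ the *minimal extension* of the phase function. Under Theorem 4.7 it corresponds to the simple module $L_\varepsilon(\psi)$ of highest weight $\psi$.

Lemmas 4.2, 4.4, Proposition 4.5 and Theorems 4.6, 4.8 are proved in Section 6.

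## 5. The discrete de Rham cohomology and Jackson integrals

In this section we assume that the data are *balanced*: $\deg z_{ij}=\deg z_{ji}=n_{ij}$ and $\Psi_i(\infty)\ne0,\infty$. The first condition holds in case (2.2). Fix nonzero constants $k_i$, $i\in I$, and put
$$Q_a=k_a\prod_{b\ne a}(t_b/t_a)^{n_{ab}}\;T_a .\tag{5.1}$$
These operators commute. In the example of Section 2 they are the shift operators of [TV], up to constants and conjugation by $\prod_{a<b}(\eta t_a-t_b)$.

Let $M\in\mathcal F$, and let $A$ have weight $\alpha$ and $\ell$ elements. The *de Rham cohomology* $H^\bullet(M_A,\kappa)$ is the cohomology of the Koszul complex of the operators $\kappa Q_a-1$ on $M_A$. Its top group is $M_A/\sum_a(\kappa Q_a-1)M_A$. Let $H^\ell_-$ be the part of this quotient on which permutations act by the sign. Write $V(M)_\alpha$ for the sum of the spaces $V(M)_D$ of weight $\alpha$.

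For each linked $D$ of weight $\alpha$ choose a point $w$ with divisor $D$ and $|p|<|w_a|\le1$. Let $\partial:\hat O\to P_D$ be antisymmetrization followed by division by the Vandermonde product. By (2.4) it gives a map $\hat M_A\to N_D$. The *Jackson integral* of $m\in M_A$ is the series
$$\mathrm J_D(m)=\sum_{n\in\mathbb Z^A}\kappa^{|n|}\ \overline{\partial\,(Q^nm)_w},\qquad |n|=\sum_an_a,\tag{5.2}$$
with coefficients in $V(M)_D$. Thus $V(M)_D^*$ serves as a space of discrete cycles.

**(5.3) Theorem.** *The series (5.2) is a formal Laurent series in $\kappa^{-1}$. Over the field $\mathbb C((\kappa^{-1}))$ we have $H^k(M_A,\kappa)=0$ for $k\ne\ell$, and the Jackson integrals define an isomorphism*
$$H^\ell_-(M_A,\kappa)\ \to\ V(M)_\alpha\otimes\mathbb C((\kappa^{-1})).$$
*The vanishing and the equality $\dim H^\ell_-=\dim V(M)_\alpha$ also hold for all but countably many $\kappa\in\mathbb C^\times$.*

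The theorem is proved in Section 6. Together with Theorems 4.7 and 4.8 it gives the next statement.

**(5.4) Corollary.** *In case (2.2), $\dim H^\ell_-(M_A^{\min},\kappa)=\dim L_\varepsilon(\psi)_\alpha$ for all but countably many $\kappa$.*

**Example.** Let $\mathfrak g=\mathfrak{sl}_2$ and $\Psi(x)=(1-q^{2k}x)/(1-x)$, $k\in\mathbb Z_{\ge0}$. If $q$ has infinite order in $E$, then $H^\ell_-$ is one-dimensional for $\ell\le k$ and zero for $\ell>k$. If $q^2$ has order $n\ge2$ in $E$, the same holds with $k$ replaced by its remainder modulo $n$.

## 6. Proofs

We use a standard property of symmetric functions: the form $\partial_{B,C}(hh')$ on $P'=P_{D-\gamma}\hat\otimes P_\gamma$ is perfect over $P_D$. Hence, for a $P'$-module $Y$ and a $P_D$-module $N$, composition with $\partial_{B,C}$ is a bijection
$$\operatorname{Hom}_{P'}(Y,P'\otimes_{P_D}N)\to\operatorname{Hom}_{P_D}(Y,N).$$
The same holds for $\partial$, and these trace maps are transitive. We refer to this as *trace duality*.

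*Proof of Lemma 2.6.* For an ordering $\tau$ of $C$ let $Z_\tau=\prod_{a<_\tau b}(y_a-y_b)^{d_{ab}}$. Then $S_D=\partial(\sum_\tau\hat OZ_\tau)$. By trace duality $\hat OS_D$ contains every $Z_\tau$.

The conditions defining $\mathcal I_C$ are preserved by $O_C$ and $W_C$. They are also preserved by the divided differences $(t_a-p^nt_b)^{-1}(1-\sigma)$, where $\sigma\in W_C$ is the reflection in $t_a=p^nt_b$. This is clear off the mirror. On the mirror it holds because $\Pi_C$ and the elements of $S_D$ are symmetric.

Let $g=\prod_{a\ne b}\prod_{0\le n<n_0}z_{ab}(p^nt_a/t_b)$ with $n_0$ large. The germ of $\Pi_C\,g\Phi_C^\circ$ at $w$ is divisible by $Z_\tau$, where $\tau$ orders the $|w_a|$ increasingly. It equals $Z_\tau$ times a unit if the $|w_a|$ are far apart. So $g\Phi^\circ_C\in\mathcal I_C$, and the stalk contains all $Z_\tau/\Pi_C$. Being stable under divided differences, the stalk equals $\Pi_C^{-1}\hat OS_D$.

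The defining conditions are invariant under simultaneous dilation of the variables, and $h$ can have poles only along resonant binomials. This gives b).

At a point where no binomial from c) vanishes we have $S_D=S_{D'}\hat\otimes S_{D''}$, so the two sides of c) have the same stalk there. This implies c), since an irreducible complex variety is not a countable union of proper subvarieties.

Finite generation is proved by induction on $|C|$. The points at which every partition $C'\sqcup C''$ has a vanishing resonant binomial form finitely many orbits of $\Gamma_C\times\mathbb C^\times$. Choose finitely many homogeneous elements which generate the localizations in c) and the stalks at representatives of these orbits. The submodule they generate has the same stalks as $\mathcal I_C$, so it equals $\mathcal I_C$. $\square$

*Proof of Lemma 3.3.* Let $\zeta'_{uv}=g_{uv}\zeta_{uv}$ and $\chi'_u=g_u\chi_u$, where the $g$ are units. The ideals $S_D$ do not change. By (3.1) the arguments of $e$ and $f$ may depend symmetrically on the variables $y_b$ of the smaller divisor. For $s$ depending on the variables $y_c$ put
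$$f'(s)=f\Bigl(s\prod_{b,c}g_{bc}\prod_cg_c\Bigr),\qquad e'(s)=e\Bigl(s\prod_{b,c}g_{cb}^{-1}\prod_{c\ne c'}g_{cc'}^{-1}\Bigr).$$
By (2.5) these are a right and a left action for the new shuffle product.

Express the extra factors in $e'(h)f'(h')$ and in $f'(h')e'(h)$ through the variables $y_a$ of the source $V_D$. In both cases the factor is
$$g_v(y')\,\frac{g_{uu}(y,y)}{g_{uv}(y,y')}\prod_a\frac{g_{av}(y_a,y')}{g_{ua}(y,y_a)} .$$
For $u=v$ and $y=y'$ it converts the right hand side of (3.2) into the one for the new data. $\square$

*Proof of Lemma 3.6.* Let $i\ne j$ and $\beta_{ij}\ne0$. Multiply both kernels between a variable $x$ of color $i$ and a variable $x'$ of color $j$ by the same factor $x-x'$. This multiplies every shuffle product by a nonzero symmetric function depending only on its weight, so the algebras $U^\pm$ do not change. Let $\zeta_{uv}$ and $\chi_u$ be the local expansions of the new kernels and of the $\psi_i$. They have the required orders, and the product in (3.5) becomes the product in (3.2).

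Decompose $V_\alpha=\bigoplus V_D$ according to supports. The relations with the power sums are the global form of (3.1). Since the spaces are finite-dimensional, the operators $e_i(h)$ and $f_i(h)$, $h\in\mathbb C[x^{\pm1}]$, split into sums over points $x$ of operators which depend only on the germ of $h$ at $x$ and change $D$ by $\mp(i,x)$.

Completion is exact, so the relations among local shuffle products are the completions of the global ones. By (3.4), $[e_i(h),f_j(h')]$ is $\delta_{ij}$ times the sum of the residues in $\mathbb C^\times$ of $hh'\,dx/x$ multiplied by (3.5). Finitely many jets of $h,h'$ can be prescribed independently, so this is equivalent to (3.2). $\square$

In the following arguments, up to Lemma 6.4, we do not use finite generation of $M_A$. It suffices that $M$ be given on the subsets of $A$.

*Proof of Lemma 4.2.* Write $x^\flat_w=(\iota^{-1}x)_w$. For fixed $x$ and $g\in\Gamma_A$ we have $(gx)_w=x_{gw}$ and $(gx)_w^\flat=x^\flat_{gw}$ for separated $w$.

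Let $T=\prod_{c\in C}T_c^{\pm1}$ and $\varphi=T\Phi_{B,A}/\Phi_{B,A}$. Fix a point $w$ of the orbit, separated well enough that (4.1) holds and $\varphi$ is a unit at all points $T^kw$, $k\ge0$. The module $X=(M_B\otimes\mathcal I_C)\Phi_{B,A}$ has stalk $\hat M_B\otimes L^\pm$ at $w$. By Lemma 2.6 it is graded by the degree in $t_C$.

If $x\in X$ has degree $j$, then $Tx=p^{\pm j}\varphi x$. Hence $x_{T^kw}=p^{\pm jk}u_kx_w$ with units $u_k$ independent of $x$, and
$$\nu(x)=p^{\mp jk}u_k^{-1}x^\flat_{T^kw}$$
does not depend on $k$ for large $k$. The map $\nu$ satisfies $\nu(hx)=h_w\nu(x)$ for $h\in O_A$. So it induces an $\hat O$-linear map $\mu$ on the stalk, and
$$\mu(x_{T^kw})=x^\flat_{T^kw}$$
for every $x\in X[R_{B,A}^{-1}]$ and large $k$. This property determines $\mu$. Applying it to $gx$, we get the same property for any point $w'=gw$ of the orbit.

Finally, let $x$ be homogeneous. When $w'$ is replaced by $Tw'$, both $x_{w'}$ and $x^\flat_{w'}$ are multiplied by the unit $p^{\pm j}\varphi_{w'}$, provided $w'$ is separated beyond a bound depending only on $x$. So the equality at $T^kw'$ implies the equality at $w'$. $\square$

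In the next lemma the function factors are multiplied and regrouped as meromorphic functions.

**(6.1) Lemma.** *a) For $B'\subset B\subset A$ we have $\mu^\pm_{B,A}(\mu^\pm_{B',B}\otimes1)=\mu^\pm_{B',A}$.*

*b) For $A=B\sqcup C^+\sqcup C^-$ we have $\mu^+_{B\cup C^-,A}(\mu^-_{B,B\cup C^-}\otimes1)=\mu^-_{B\cup C^+,A}(\mu^+_{B,B\cup C^+}\otimes1)$.*

*c) For any $B,B'\subset A$ we have $\iota_{B',A}\,\mu^\pm_{B,A}=(\mu^\pm_{B\cap B',B'}\otimes1)(\iota_{B\cap B',B}\otimes1)$ after inverting $R_{B',A}$.*

*Proof.* If every $\mu$ is replaced by $\iota^{-1}$, each identity follows from (2.9) after all the binomials involved are inverted. Apply it to an element $x$ whose factors from the standard systems are homogeneous. Only finitely many binomials are needed to write the resulting equality.

Now move the blocks of variables towards their limits by powers of their shifts. In a) the blocks are $B\setminus B'$ and $C$, with $C$ far ahead. In b) they are $C^+$ and $C^-$, and in c) only $C$ moves. All our binomials become units, except for those of $R_{B',A}$ in c), which are inverted. By Lemma 4.2 the germ of the equality is then the required identity evaluated on $x_w$.

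By homogeneity, moving the blocks further only multiplies $x_w$ by a unit. The germs $x_w$ generate the source of the maps, so the identities hold. $\square$

*Proof of Lemma 4.4.* Under trace duality, claims a) and b) of Lemma 6.1 are equivalent to the three associativity identities of a bimodule. $\square$

Claim c) gives the following rule for splitting a set $C$ of variables off a product.

**(6.2) Lemma.** *The element $\iota_{B,A}(s*m)$ is a sum over subsets $C_1\subset C$. To obtain the term for $C_1$, split $C_1$ off $s$ by (2.7) and split $C\setminus C_1$ off $m$ by $\iota$. Multiply by those factors $\zeta(y_a,y_b)$, with $y_a$ a variable of $s$ and $y_b$ a variable of $m$, which involve $C$. Then take the product $*$ in the remaining variables. The same rule holds for $m*s$, with the factors $\zeta(y_b,y_a)$ and the extra factor $y^\omega_{C_1}$.*

*Proof.* Group the shuffles in (4.3) by the set $C_1$ of variables from $C$ assigned to $s$, and apply Lemma 6.1 c). The denominators between $B$ and $C$ are inverted. Those inside $C$ cancel in the sum over subsets $C_1$ with a given divisor, as in (2.5). $\square$

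Write $V=N/N^+$ and $\delta=\prod_cy_c\prod_{b,c}(y_b-y_c)$. The germs of elements of $R_{B,A}$ divide powers of $\delta$. By Lemma 6.1 c) with $B'=B$, the map $\mu^+_{B,A}$ becomes bijective when $\delta$ is inverted. For $B\ne A$ its image lies in $\hat O\otimes N^+_D$ by trace duality.

A nonmaximal prime of $\hat O$ misses some $y_a$. It then misses $\delta$ for the set $C$ of all $c$ such that $y_c-y_a$ lies in the prime. Therefore *$V_D$ is an $\mathfrak m$-torsion module.* If $D$ is not linked, then for some $B\neq A$ all elements of $R_{B,A}$ are units on the orbit. In that case $\mu^+_{B,A}$ is bijective and $V_D=0$.

It follows that inverting $\delta$ in $V_{D-\gamma}\otimes S_\gamma$ amounts to inverting $\prod y_c$. So for $m\in N_D$ the element $\iota_{B,A}(m)/\zeta_{C,B}$ defines a *component*
$$c_\gamma(m)\in V_{D-\gamma}\otimes S_\gamma[y^{-1}],\qquad c_0(m)=\bar m .$$
The maps $c_\gamma$ are $P_D$-linear.

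Let $S^\circ\subset S^\times$ be the shuffle algebras generated by polynomials and by Laurent polynomials in one variable. Using the pairing (A.1), put
$$\varphi_m(x)=\langle x,c_\gamma(m)\rangle\in V_{D-\gamma},\qquad x\in S^\times_\gamma .$$

**(6.3) Lemma.** *a) Let $s\in S_\gamma$ and $|\gamma'|\le|\gamma|$. Then $c_{\gamma'}(s*m)$ equals $\bar m\otimes s$ if $\gamma'=\gamma$, and is zero otherwise. In particular, the operators $e(h)$ are well defined on $V$.*

*b) For $h\in S_u^\circ$ and $x\in S^\times$ we have $\varphi_m(h*x)=e(h)\varphi_m(x)$.*

*c) Relation (3.2) holds.*

*Proof.* a) A term of Lemma 6.2 vanishes in $V$ if some variable of $s$ stays outside $C$. At most one term survives, and its factor $\zeta_{C,B}$ cancels. Hence $c_u(N^+)$ consists of power series.

b) Let $x\in S^\times_\gamma$. By (2.9) we can compute $c_{\gamma+u}(m)$ by first splitting off the variables $C$ of $\gamma$ and then one more variable $y$. So applying $c_u$ to the first factor of $\iota_{B,A}(m)/\zeta_{C,B}$ gives
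$$c_{\gamma+u}(m)\Big/\prod_{c\in C}\zeta(y_c,y),$$
expanded for $|y|\ll|y_c|$. Multiplying by $h(y)$ and taking the residue in $y$ gives $(e(h)\otimes1)c_\gamma(m)$. Now pair with $x$ and use (A.1).

c) By Lemma 6.2, $c_u(m*h')$ has two terms. If the variable $y$ is taken from $m$, the factor $\zeta(y,y')$ cancels and the term is $f(h')c_u(m)$. If $y$ is taken from $h'$, which requires $u=v$, the term is $h'(y)\,y^{\omega_u}\prod_a\bigl(\zeta(y_a,y)/\zeta(y,y_a)\bigr)\,\bar m$. $\square$

**(6.4) Lemma.** *Let $D\neq0$.*

*a) An element of $N_D^+$ with zero components is zero.*

*b) If $e(h)\bar m=0$ for all $u$ and $h\in S_u$, then $m$ is the sum of an element of $N^+_D$ and an $\mathfrak m$-torsion element.*

*Proof.* Let $N^k\subset N_D$ be generated by the products $s*m$ with $s\in S_\gamma$, $|\gamma|\ge k$. By associativity the product induces a surjection
$$\bigoplus_{|\gamma|=k}V_{D-\gamma}\otimes S_\gamma\to N^k/N^{k+1}.$$
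By Lemma 6.3 a) the components give a left inverse to it. This proves a).

For b), we kill the components of degree $k=1,2,\dots$ one after another. At stage $k$ we have $\varphi_m(h*x)=e(h)\varphi_m(x)=0$ for $x$ of degree $k-1$. For $k=1$ this is the assumption, and for $k>1$ the previous components are already zero. By Lemma A.3, $c_\gamma(m)\in V_{D-\gamma}\otimes S_\gamma$ for $|\gamma|=k$. So subtracting an element of $N^k$ kills these components and does not change the earlier ones.

In the end $c_\gamma(m)=0$ for all $\gamma\ne0$. Since $V_D$ is $\mathfrak m$-torsion, $\mathfrak m^nm\subset N^+_D$ for some $n$. Then $\mathfrak m^nm=0$ by a). $\square$

*Proof of Proposition 4.5.* By Lemma 6.3 b), $e(h_k)\cdots e(h_1)\bar m=\varphi_m(h_k*\dots*h_1)$. So the operators $e(h)$ define a left action of $S^\circ$. It extends to $S$ because the components have poles of bounded order. Linearity (3.1) holds by construction, and (3.2) is Lemma 6.3 c).

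The stalk $\hat M_A$ is generated by the germs of finitely many elements at all points of the orbit. For any $K$, all but finitely many points of an orbit are separated by $K$ for some $B\ne A$ and some sign, since the numbers $0,\log|w_a|$ then have a large gap. So all but finitely many of these germs lie in the images of the maps $\mu^\pm$. By induction on $|A|$ the stalk is finitely generated. Hence the $\mathfrak m$-torsion module $V_D$ is finite-dimensional. $\square$

**(6.5) Lemma.** *a) $S^\times$ is a free left $S^\circ$-module with a homogeneous basis containing $1$.*

*b) Every linear functional on $S^\times_\gamma$ which vanishes on $S^\circ_+*S^\times$ has the form $\langle\,\cdot\,,s\rangle$ with $s\in S_\gamma$.*

*Proof.* Consider the left $S$-module $N_D=S_D[y^{-1}]$, with the splitting maps $\iota$ given by (2.7) and $\mu^+$ given by multiplication of functions. The proofs of Lemma 6.3 a), b) and Lemma 6.4 use only these structures, so they apply to $N$. Here $V_0=\mathbb C$, $c_D(x)=x$, and $N$ has no torsion. Taking homogeneous parts shows that $N^+\cap S^\times=S^\circ_+*S^\times$.

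Choose homogeneous elements $x_j\in S^\times$, including $1$, whose classes form a basis of $S^\times/(S^\circ_+*S^\times)$. They generate $S^\times$ over $S^\circ$, by induction on the number of variables. Given a relation $\sum s_j*x_j=0$, apply $c_\gamma$, where $\gamma$ is the divisor of a nonzero $s_j$ with the fewest variables. Lemma 6.3 a) gives a linear dependence among the $\bar x_j$. This proves a).

Let $x\in S^\times_D$ and $\bar x\ne0$. Applying Lemma 6.4 b) repeatedly, we find $s\in S^\circ_D$ with $\langle s,x\rangle=e(s)\bar x\ne0$. The pairing is symmetric, so $S^\times/(S^\circ_+*S^\times)$ embeds into the dual of $S^\circ$. The pairing is homogeneous, and the homogeneous parts of $S^\circ_\gamma$ are finite-dimensional. This proves b). $\square$

*Proof of Theorem 4.6.* We construct an inverse functor by induction on $|A|$. Let $V\in\mathcal O$, and put $M_\varnothing=V_0$. Suppose that the modules $M_B$ and the maps $\iota$ are constructed for $|B|<\ell$, and that $V(M)$ is identified with $V$ in degrees less than $\ell$. Let $|A|=\ell$.

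*Step 1. The maximal extension.* For $B\ne A$ put $X_B=M_B\otimes\mathcal I_{B,A}$. After $R_{B,A}R_{B',A}$ is inverted, both $X_B$ and $X_{B'}$ are identified with $X_{B\cap B'}$. By (2.9) these identifications satisfy the cocycle condition. Let $M^*\subset\bigoplus_BX_B$ be the $O_A\rtimes W_A$-module of compatible families. Localization is exact, so $M^*[R^{-1}_{B,A}]=X_B$. Thus $M^*$ has maps (2.8) satisfying (2.9).

At a point which is not linked, $M^*$ has the stalk of some $X_B$ and satisfies (2.4). At a linked point, consider the open subsets of $\operatorname{Spec}\hat O$ on which the sets $R_{B,A}$ are invertible. They miss the closed point, and we saw after Lemma 6.2 that they cover everything else. By flatness, $\hat M^*$ is the module of sections of a sheaf on the punctured spectrum.

The inertia group of a nonmaximal prime preserves the set $C$ attached to this prime after Lemma 6.2, and $X_B$ satisfies descent for $\mathbf S_{D-\gamma}\times\mathbf S_\gamma$. Descent can be checked on inertia groups, so the sheaf descends to the punctured spectrum of $P_D$. Taking sections commutes with the flat extension $P_D\subset\hat O$. Hence $M^*$ satisfies (2.4), and its invariants $N_D^*$ have the following property:

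$(*)$ *$N^*_D$ has no $\mathfrak m$-torsion, and every $P_D$-linear map $\mathfrak m^n\to N_D^*$ is multiplication by an element of $N^*_D$.*

Lemmas 4.2, 4.4 and 6.1–6.4 apply to $M^*$ together with the modules $M_B$. They give $N_D^+\subset N_D^*$ and the $\mathfrak m$-torsion module $V_D^*=N_D^*/N_D^+$, with operators $e$ and $f$.

*Step 2. The map $V_D\to V_D^*$.* Let $D$ be linked. Call a linear map $\varphi:S^\times\to V$ *admissible* if $\varphi(S^\times_\gamma)\subset V_{D-\gamma}$ and $\varphi(s*x)=e(s)\varphi(x)$ for $s\in S^\circ$.

We claim that $m\mapsto\varphi_m$ is a bijection from $N_D^+$ onto the set of admissible maps with $\varphi(1)=0$. It is injective by Lemma 6.4 a), since $\varphi_m$ determines the components of $m$. Let $\varphi$ be admissible with $\varphi(1)=0$, and let $k$ be the least degree in which $\varphi$ is nonzero. In degree $k$ it vanishes on $S^\circ_+*S^\times$. By Lemmas 6.5 b) and 6.3 a), it agrees up to degree $k$ with $\varphi_m$ for some $m\in N^k$. Subtracting and repeating proves the claim.

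Symmetric polynomials $a\in P_D$ act on admissible maps through $P_{D-\gamma}\otimes P_\gamma$. By (3.1) this preserves admissibility, and $a\varphi_m=\varphi_{am}$.

Let $v\in V_D$, and let $\mathfrak m^nv=0$. By Lemma 6.5 a) there is an admissible $\varphi$ with $\varphi(1)=v$. For every polynomial $a\in\mathfrak m^n$ we have $(a\varphi)(1)=0$, so $a\varphi=\varphi_{m(a)}$ for a unique $m(a)\in N_D^+$. The map $a\mapsto m(a)$ is linear over polynomials and therefore extends to $\mathfrak m^n$. By $(*)$ there is $m\in N_D^*$ with $m(a)=am$.

The restriction of $\varphi$ to $S_u^\times=\mathbb C[y^{\pm1}]$ is given by a series in $V_{D-u}((y))$, because $e(y^k)v=0$ for large $k$. The polynomial $(\sum y_a)^n$ acts invertibly on such series. So this series equals $c_u(m)$, and
$$e(h)\bar m=e(h)v\qquad\text{for all }u\text{ and }h\in S_u.$$
By Lemma 6.4 b) and $(*)$, this property determines $\bar m\in V_D^*$. We obtain a map $\rho:V_D\to V_D^*$, $v\mapsto\bar m$. By uniqueness it is $P_D$-linear. It also commutes with $f$, since (3.2) expresses $ef$ through operators in lower degrees.

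*Step 3. The stalks.* For linked $D$ put
$$N_D=V_D\times_{V_D^*}N_D^*,\qquad \hat M^\sharp=\hat O\otimes_{P_D}N_D .$$
Define products with values in $N_D$ by $(0,\,s*m)$ and $(f(s)\bar m,\,m*s)$. The bimodule identities hold because they hold in both factors. By trace duality these products come from maps $\mu^\pm:\hat M_B\otimes L^\pm\to\hat M^\sharp$. These maps lift the maps $\mu^\pm$ of $M^*$ and satisfy Lemma 6.1 a), b).

The module $N_D$ is an extension of $V_D$ by $N_D^+$, so it is finitely generated. The kernel $\mathcal K$ and the cokernel $\mathcal K'$ of $\hat M^\sharp\to\hat M^*$ are $\mathfrak m$-torsion.

*Step 4. The module $M_A$.* Let $\Omega$ be the set of linked points and let $m\in M^*$. For each $B\ne A$ and each sign, the element
$$\mu^\pm_{B,A}\bigl((\iota_{B,A}m)_w\bigr)\in\hat M^\sharp\tag{6.6}$$
is defined for separated $w\in\Omega$, and it lifts $m_w$.

Suppose that $w$ is sufficiently separated in two ways. The two sets $C$ are nested if the signs agree, and disjoint otherwise. Apply Lemma 4.2 to the finitely many elements of $M_B$ which occur in $\iota_{B,A}m$. Then (2.9) and Lemma 6.1 a), b) show that the two lifts (6.6) coincide. So $m_w$ has a *canonical lift* for all but finitely many $w\in\Omega$.

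Let $M_A$ be the set of pairs $\bigl(m,(m^\sharp_w)_{w\in\Omega}\bigr)$ in which $m\in M^*$, each $m_w^\sharp$ lifts $m_w$, and all but finitely many of the lifts are canonical. This is an $O_A\rtimes W_A$-module, and there is an exact sequence
$$0\to\bigoplus_{w\in\Omega}\mathcal K\to M_A\to M^*\to\bigoplus_{w\in\Omega}\mathcal K' .$$
For $B\neq A$, inverting $R_{B,A}$ kills both sums. Hence $M_A$ inherits the maps (2.8), and it has the same stalks as $M^*$ outside $\Omega$. At a linked point, the five lemma identifies its stalk with $\hat M^\sharp$. So (2.4) holds.

Choose finitely many elements of $M_A$ which generate all the localizations $X_B$ and the stalks at representatives of $\Omega/\Gamma_A$. This is possible by the induction hypothesis and Lemma 2.6. The submodule they generate has the same stalks as $M_A$. So $M_A$ is finitely generated.

By (6.6), the asymptotic maps of $M_A$ are those of Step 3. Therefore $V(M)_D=V_D$, compatibly with $e$ and $f$. This completes the induction. All the steps are functorial in $V$.

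*Step 5. The other composition.* Let $M\in\mathcal F$ and $V=V(M)$. Suppose that the construction returns $M$ in degrees less than $\ell$. The maps $\iota$ define a morphism $M_A\to M^*$ which commutes with $\mu^\pm$ and with the components. So the induced map $V_D\to V_D^*$ is $\rho$. By Lemma 6.4 a), the morphism is bijective on $N_D^+$. Hence $N_D=V_D\times_{V_D^*}N_D^*$.

By Lemma 4.2, the rule $m\mapsto(m,(m_w)_{w\in\Omega})$ maps $M_A$ into the module of Step 4. This map is bijective on all stalks, so it is an isomorphism. It is natural in $M$. $\square$

*Proof of Theorem 4.8.* Run the preceding construction with $L_0=\mathbb C$, defining $L_D\subset V_D^*$ at each stage as the span of the images of $f$. This module is finitely generated and $\mathfrak m$-torsion, so it is finite-dimensional. By Lemmas 6.3 and 6.4 b) we get an object of $\mathcal O$ with the required properties.

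Here $\mathcal K=0$, so $M_A^{\min}\subset M^*$. By induction $M^{\min}_A$ has no torsion over $O_A$. Hence $\iota_{\varnothing,A}$ embeds it into $\mathbb C(t)\Phi_A$.

The bimodule $N$ is generated by $N_0$. So the stalk of $M_A^{\min}$ is generated, under $\hat O$ and $\partial$, by the germs of $\Phi_A$ at those points of the orbit where the numbers $0,\log|w_a|$ are far apart. Up to a unit, such a germ depends only on the order of these numbers.

A nonzero submodule of $\mathbb C(t)\Phi_A$ contains $h\Phi_A$ for some nonzero $h\in O_A$. For each order the corresponding points are Zariski dense, so $h$ is a unit at one of them. If the submodule satisfies (2.4), its stalks are stable under $\partial$. They therefore contain the stalks of $M_A^{\min}$. $\square$

*Proof of Theorem 5.3.* Let $\ell\ge1$ and $Q_C=\prod_{c\in C}Q_c$. We first show that for any $m\in M_A$ and $C\ne\varnothing$ there is a relation
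$$a_0m+a_1Q_Cm+\dots+a_kQ_C^km=0,\qquad a_0\in R_{B,A},\tag{6.7}$$
in which the Newton polytope of every $a_j\in O_A$ lies in that of $a_0$.

Choose $r\in R_{B,A}$ such that $\iota(rm)$ is a sum of homogeneous elements of $(M_B\otimes\mathcal I_C)\Phi_{B,A}$. On each of them $Q_C$ acts as a nonzero constant times the same function $\varphi$. Because the data are balanced, $\varphi$ is a ratio of two elements of $R_{B,A}$ with equal Newton polytopes. So some polynomial in $\varphi^{-1}Q_C$ with nonzero constant term kills $rm$ in $M_A[R_{B,A}^{-1}]$. Multiplying by a suitable element of $R_{B,A}$ gives (6.7).

*The filtration.* Fix a finite set $M^0$ generating $M_A$ over $O_A\rtimes\Gamma_A$, and put $F^k=\sum_{|n|\ge k}O_AQ^nM^0$. Let $\Omega_0$ be the finite set of linked points with $|p|<|w_a|\le1$. For $w\in\Omega_0$ let $X_w\subset\hat M_A$ be the sum of the images of $\mu^+_{B,A}$, $B\ne A$, and put $\tilde V_w=\hat M_A/X_w$. This space is finite-dimensional for the same reasons as $V_D$. Since $\partial X_w=N_D^+$, the map $\partial$ identifies the sign part of $\tilde V_w$ with $V(M)_D$.

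If some $n_a$ is large, the point $p^nw$ is $(B,+)$-separated for some $B\neq A$. Then $(Q^nm)_w\in X_w$. This proves the first claim of the theorem, and shows that the stalk $F^k_w$ lies in $X_w$ for large $k$. The formula for $\nu$ in the proof of Lemma 4.2 shows that $X_w\subset F_w^k$ for all $k$. So the $F^k_w$ induce a finite filtration of $\tilde V_w$.

By (6.7), every element of $F^0/F^1$ is killed by an element of each $R_{B,A}$, $B\ne A$. Its support is a subvariety contained in the countable set $\Omega$, hence is finite. Therefore
$$F^0/F^1=\bigoplus_{w\in\Omega_0}\ \bigoplus_{n\in\mathbb Z^A}F_w^{|n|}/F_w^{|n|+1}.\tag{6.8}$$

Fix one of the operators $Q_a$ and call it $Q_1$. Let $\Lambda^0=\mathbb C[(Q_a/Q_1)^{\pm1}][[Q_1]]$ and $\Lambda=\Lambda^0[Q_1^{-1}]$. The ring $\Lambda$ is flat over $\mathbb C[Q_a^{\pm1}]$. Let $Y$ be the $\Lambda^0$-span of $F^0$ in $\Lambda\otimes M_A$. It is spanned by the elements $t^dm$, $d\in\mathbb Z^A$, $m\in M^0$.

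*The module $Y$ is finitely generated.* We use a reduction of the type introduced in [BS]. Let $d$ have large Euclidean norm $\|d\|$. Among the numbers $0,d_a$ there is a gap of length at least $\|d\|/\ell^2$. Let $C$ be the set of indices on the side of the gap which does not contain $0$.

The Newton polytope of $a_0$ in (6.7) is a translate of a sum of segments, whose directions are the exponents of $t_c$ and $t_c/t_b$. So the linear form $(d,\cdot)$ has its maximum at a single vertex $j_0$, and at the other lattice points it is smaller by at least a constant times $\|d\|$.

Multiply (6.7) by $t^{d-j_0}$ and move the operators $Q_C$ to the left. The coefficient of $t^dm$ is a polynomial in $Q_C$ with nonzero constant term, hence a unit of $\Lambda^0$. The other terms are $\Lambda^0$-multiples of elements $t^{d+j-j_0}m$, and
$$\|d+j-j_0\|^2=\|d\|^2+2(d,j-j_0)+O(1)<\|d\|^2 .$$
So finitely many elements $t^dm$ generate $Y$.

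*The Jackson map.* Define a $\Lambda$-linear map
$$\mathrm J:\Lambda\otimes M_A\to\bigoplus_{w\in\Omega_0}\tilde V_w\otimes\Lambda,\qquad m\mapsto\sum_{w,n}(Q^nm)_w\otimes Q^{-n}.$$
Let $Y'$ be the set of series $\sum v_{w,n}\otimes Q^{-n}$ with $v_{w,n}\in F_w^{|n|}/X_w$. This is a free $\Lambda^0$-module of finite rank which spans the target over $\Lambda$, and $\mathrm J(Y)\subset Y'$.

By (6.8) the composition
$$F^0/F^1\to Y/Q_1Y\to Y'/Q_1Y'$$
is bijective. Its first arrow is surjective, so the second is bijective. By Nakayama's lemma $Y\to Y'$ is an isomorphism, and therefore so is $\mathrm J$.

Thus $\Lambda\otimes M_A$ is free over $\Lambda$. The de Rham complex over $\mathbb C((\kappa^{-1}))$ computes its derived specialization at $Q_a=\kappa^{-1}$. So the cohomology lies in the top degree and equals $\bigoplus_w\tilde V_w\otimes\mathbb C((\kappa^{-1}))$. This identification commutes with permutations. Taking sign parts gives the isomorphism of the theorem.

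Finally, the reduction above inverts only countably many polynomials in the $Q_C$. After they are inverted, $M_A$ is finitely generated over the localization of $\mathbb C[Q_a^{\pm1}]$. So the cohomology is finitely generated over the corresponding localization of $\mathbb C[\kappa^{\pm1}]$. Its dimension therefore has the generic value for all but countably many $\kappa$. $\square$

## Appendix A. Basic facts about the shuffle algebra

The spaces $S^\circ_\gamma$ and $S^\times_\gamma=S_\gamma^\circ[y^{-1}]$ are homogeneous ideals in the rings of symmetric polynomials and symmetric Laurent polynomials. The space $S_\gamma$ is the completion of $S_\gamma^\circ$. For Laurent polynomials $h_1,\dots,h_k$ in one variable and $F\in S^\times_\gamma$ put
$$\langle h_k*\dots*h_1,\,F\rangle=\operatorname{Res}_{y_1}\cdots\operatorname{Res}_{y_k}\ \frac{h_1(y_1)\cdots h_k(y_k)\,F(y_1,\dots,y_k)}{\prod_{r<s}\zeta(y_r,y_s)},\tag{A.1}$$
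where the fraction is expanded for $|y_1|\gg\dots\gg|y_k|$, cf. [E], [N1].

**(A.2) Lemma.** *Formula (A.1) defines a symmetric homogeneous bilinear form on $S^\times_\gamma$. It extends to $F\in S_\gamma[y^{-1}]$.*

*Proof.* For an ordering $\sigma$ of the variables put $\zeta_\sigma=\prod_{a<_\sigma b}\zeta(y_a,y_b)$, and let $\bar\sigma$ be the reverse ordering. Let $F=g_1*\dots*g_k$. Then (A.1) is a sum over label-preserving matchings of the $h$'s with the $g$'s. A matching gives two orderings of the same variables, $\sigma$ from the $h$'s and $\tau$ from the $g$'s.

The corresponding term contains $\zeta_\tau/\zeta_\sigma=\zeta_{\bar\sigma}/\zeta_{\bar\tau}$. This ratio involves only the pairs on which the two orderings disagree. So its expansion does not change if we pass to the domain where the absolute values increase along $\tau$. Summing over matchings in that domain, we get formula (A.1) for $\langle g_1*\dots*g_k,\,h_k*\dots*h_1\rangle$.

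So the expression is symmetric, and it depends only on the two shuffle products. By homogeneity, only finitely many homogeneous parts of $F$ contribute to it. $\square$

**(A.3) Lemma.** *An element $F\in S_\gamma[y^{-1}]$ lies in $S_\gamma$ if and only if $\langle S_+^\circ*S^\times,F\rangle=0$.*

*Proof.* We may assume that $F$ is homogeneous. The vanishing means that, for every ordering, the expansion of $F/\zeta_\sigma$ has no negative powers of the last variable $y_k$. The expansions of $\zeta_\sigma^{\pm1}$ have no such powers. So the vanishing means that $F$ is a polynomial.

It remains to show that a polynomial in $S^\circ_\gamma[y^{-1}]$ lies in $S_\gamma^\circ$. The ideal $S^\circ_\gamma$ is invariant under the translations $y_a\mapsto y_a+\lambda$, and so are its associated primes. No proper translation-invariant prime contains $\prod y_a$. Hence $\prod y_a$ is not a zero divisor modulo $S_\gamma^\circ$. $\square$

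## References

[A] K. Aomoto, *$q$-analogue of de Rham cohomology associated with Jackson integrals, I, II*, Proc. Japan Acad. **66** Ser. A (1990), 161–164, 240–244.

[AK] K. Aomoto and Y. Kato, *A $q$-analogue of de Rham cohomology associated with Jackson integrals*, in Special Functions (Okayama, 1990), Springer, 1991, 30–62.

[AO] M. Aganagic and A. Okounkov, *Elliptic stable envelopes*, J. Amer. Math. Soc. **34** (2021), 79–133.

[B] A. Beilinson, *How to glue perverse sheaves*, Lecture Notes in Math. **1289** (1987), 42–51.

[BFS] R. Bezrukavnikov, M. Finkelberg and V. Schechtman, *Factorizable sheaves and quantum groups*, Lecture Notes in Math. **1691**, Springer, 1998.

[BS] R. Bieri and R. Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. **41** (1980), 439–464.

[E] B. Enriquez, *On correlation functions of Drinfeld currents and shuffle algebras*, Transform. Groups **5** (2000), 111–120.

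[EM] P. Etingof and A. Moura, *On the quantum Kazhdan–Lusztig functor*, Math. Res. Lett. **9** (2002), 449–463.

[FO] B. Feigin and A. Odesskii, *Quantized moduli spaces of the bundles on the elliptic curve and their applications*, in Integrable Structures of Exactly Solvable Two-Dimensional Models of Quantum Field Theory, Kluwer, 2001, 123–137.

[FR] I. Frenkel and N. Reshetikhin, *Quantum affine algebras and holonomic difference equations*, Comm. Math. Phys. **146** (1992), 1–60.

[GT] S. Gautam and V. Toledano Laredo, *Elliptic quantum groups and their finite-dimensional representations*, arXiv:1707.06469.

[KaS] M. Kapranov and V. Schechtman, *Shuffle algebras and perverse sheaves*, Pure Appl. Math. Q. **16** (2020), 573–657.

[KhS] S. Khoroshkin and V. Schechtman, *Factorizable $D$-modules*, Math. Res. Lett. **4** (1997), 239–257.

[KL] D. Kazhdan and G. Lusztig, *Tensor structures arising from affine Lie algebras, I–IV*, J. Amer. Math. Soc. **6** (1993), 905–1011; **7** (1994), 335–453.

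[KoS] M. Kontsevich and Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, Commun. Number Theory Phys. **5** (2011), 231–352.

[N1] A. Neguț, *Quantum loop groups for arbitrary quivers*, arXiv:2209.09089.

[N2] A. Neguț, *Category $\mathcal O$ for quantum loop algebras*, arXiv:2501.00724.

[NT] A. Neguț and A. Tsymbaliuk, *Quantum loop groups and shuffle algebras via Lyndon words*, arXiv:2102.11269.

[SV] V. Schechtman and A. Varchenko, *Arrangements of hyperplanes and Lie algebra homology*, Invent. Math. **106** (1991), 139–194; *Quantum groups and homology of local systems*, in Algebraic Geometry and Analytic Geometry (Tokyo, 1990), Springer, 1991.

[TV] V. Tarasov and A. Varchenko, *Geometry of $q$-hypergeometric functions, quantum affine algebras and elliptic quantum groups*, Astérisque **246** (1997).

[YZ] Y. Yang and G. Zhao, *Quiver varieties and elliptic quantum groups*, arXiv:1708.01418.
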